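# The Ruelle zeta function at zero for generic Anosov metrics and contact flows in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Cekić, Delarue, Dyatlov and Paternain on resonant forms at zero, for contact forms and for Riemannian metrics, in every dimension. For an open and dense set of Anosov metrics on a closed oriented manifold, the order of the Ruelle zeta function at zero is given by an explicit formula in the Betti numbers.

## 1. Results

Let $M$ be a closed connected manifold of dimension $2n+1$. We call a contact form $\alpha$ *Anosov* if its Reeb field $X$ generates an Anosov flow $\varphi_t$ with orientable bundles $E_u,E_s$. A metric on a closed connected oriented manifold $\Sigma^{n+1}$ is *Anosov* if its geodesic flow is. This includes all negatively curved metrics. Spaces of forms and metrics carry the $C^\infty$ topology.

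Let $m_R(0)$ be the order at $0$ of the meromorphic continuation of $\zeta_R(\lambda)=\prod_\gamma(1-e^{i\lambda\ell_\gamma})$, where $\gamma$ runs over the primitive closed orbits and $\ell_\gamma$ is the period.

Put $\omega=d\alpha$ and $N=\mathcal L_X$. Let $E_u^*$ and $E_s^*$ be the annihilators of $\mathbb RX\oplus E_u$ and $\mathbb RX\oplus E_s$. The generalized resonant forms at zero are
$$C^k=\{u\in\mathcal D'(M;\wedge^kT^*M):\ \iota_Xu=0,\ \mathrm{WF}(u)\subset E_u^*,\ N^lu=0\text{ for some }l\}.$$

Call $\alpha$ **good** if every element of every $C^k$ is closed. Then $N=0$ on each $C^k$, so there are no Jordan blocks. Moreover (see §3),
$$\dim C^k=\dim C^{2n-k}=\beta_k:=\sum_{j\ge0}b_{k-2j}(M)\qquad(k\le n),$$
$$m_R(0)=\sum_{k=0}^n(-1)^{n+k}(n+1-k)\,b_k(M).\tag{1}$$

Conjecture 1 of Cekić–Delarue–Dyatlov–Paternain [CDDP] is equivalent to the statement that a generic Anosov contact form is good. They also propose the analogue for negatively curved metrics.

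**Previous results.**

- Fried [F] computed $m_R(0)$ for hyperbolic manifolds.
- Dyatlov–Zworski [DZ17] showed that every Anosov contact form is good when $n=1$.
- [CDDP, Theorems 1 and 4] showed that generic small conformal perturbations of a hyperbolic 3-manifold, or of its contact form, are good. There $m_R(0)=4-b_1$, while the hyperbolic value is $4-2b_1$.
- Humbert–Tao [HT, Theorem 5] showed that in a connected open set of Anosov metrics, either no metric is good or an open dense set is. Hence good metrics are dense in the component of a hyperbolic metric in dimension 3.

To my knowledge, the conjecture was open in all other cases.

**Theorem A.** In every dimension, good forms are open and dense among Anosov contact forms on $M$.

**Theorem B.** On every closed connected oriented manifold $\Sigma$, good metrics are open and dense among Anosov metrics. For these metrics,
$$m_R(0)=\delta+\sum_{j=1}^{\dim\Sigma}(-1)^{j+1}j\,b_j(\Sigma),$$
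where $\delta=1$ if $\chi(\Sigma)=0$ and $\delta=0$ otherwise.

**Theorem C.** Let $(\Sigma,g_H)$ be a closed connected oriented hyperbolic manifold of any dimension. There is an open dense set of $f\in C^\infty(\Sigma;\mathbb R)$ such that $e^{-2\tau f}g_H$ is good for all sufficiently small $\tau\ne0$.

In dimension 3, Theorem B gives $4-b_1$ on every component of the space of Anosov metrics, and Theorem C is part 2 of [CDDP, Theorem 1]. In dimension 5 the generic order is $6-3b_1+b_2$, whereas the hyperbolic one is $6-4b_1+2b_2$.

**Method.** A first variation argument, extending that of [CDDP], shows that failure of the conjecture forces a product of resonant and coresonant forms to vanish. For metrics, only the pushforward of the product to $\Sigma$ has to vanish. Full support of the factors does not by itself prevent a product from vanishing [D].

We deform the flow within its component and rescale the product at a connecting orbit, where it converges to a contraction of a *tensor* product. For metrics we also average over random conformal perturbations. This isolates the contribution of one geodesic to the pushforward.

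By [DZ17] we may assume $n\ge2$.

## 2. Background

Define the coresonant spaces $C^k_*$ by replacing $E_u^*$ with $E_s^*$. Products and pullbacks of distributions are taken using the wavefront calculus of [H, §8.2]. We use standard hyperbolic dynamics [FH], including transitivity of contact Anosov flows, and the following facts.

**(F1)** [DZ16]. Let $P_\gamma$ be the linearized Poincaré map and $\ell_\gamma^\sharp$ the primitive period. The function
$$\zeta_k(\lambda)=\exp\Big(-\sum_\gamma\frac{\ell_\gamma^\sharp\, e^{i\lambda\ell_\gamma}\operatorname{tr}\wedge^kP_\gamma}{\ell_\gamma\,|\det(1-P_\gamma)|}\Big),$$
where the sum is over all closed orbits, extends to an entire function. Its order at $0$ is $\dim C^k$, and $m_R(0)=\sum_k(-1)^{n+k}\dim C^k$.

**(F2)** See [CDDP, §2.3]; the argument is the same in all dimensions. The pairing $\int\alpha\wedge u\wedge v$ is nondegenerate on $C^k\times C_*^{2n-k}$, and the transpose of $N$ is $-N$. For $k\le n$, wedging with $\omega^{n-k}$ is an isomorphism $C^k\to C^{2n-k}$, and likewise for $C_*$.

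**(F3)** [DR, Theorem 2.1]. The complex $(C^\bullet\oplus\alpha\wedge C^{\bullet-1},d)$ computes $H^\bullet(M;\mathbb C)$.

**(F4)** [B]; see also [CDDP, §4.1]. Near a given Anosov form, let $\Pi_\alpha$ be the spectral projector on $k$-forms for the resonances in a small fixed disc about $0$. It has constant rank. On the boundary circle, the resolvent is locally uniformly bounded on $\alpha$-independent Sobolev spaces of variable order $s+r\mathbf m$, whenever $r>r_0+|s|$. Here $|\mathbf m|\le1$, and $\mathbf m=1$ near $E_s^*$.

**(F5)** Cone criterion; see [Wo]. A Reeb flow is Anosov if $\ker\alpha$ carries a smooth nondegenerate quadratic form $q$ with $\mathcal L_Xq>0$.

We record some consequences of (F4). The range of $\Pi_\alpha$ has a local frame $e_i=\Pi_\alpha a_i$, with fixed smooth forms $a_i$. By the resolvent identity, each derivative in a parameter $\tau$ costs one unit of $s$. Taking $s=|\nu|+1$ and $r=r_0+s+1$ gives
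$$\partial_\tau^\nu e_i\ \text{ is locally bounded in }H^{-s_0-|\nu|},\quad s_0\text{ independent of }\nu.\tag{2}$$
Now take $r$ large and use ellipticity and propagation of singularities. For any closed conic neighbourhood $\Gamma$ of $E_u^*$, the $e_i$ and their parameter derivatives are then locally continuous with values in $\mathcal D'_\Gamma$. The same holds for coresonant forms, with $E_s^*$.

Call a family *regular* if its coefficients in these frames are continuous together with all directional derivatives. Every space of forms or tensors used below is cut out by linear equations with such coefficients. Its dimension is therefore upper semicontinuous. Where the dimension is constant, each element extends locally to a regular family.

We treat three settings at once. Let $\mathcal V$ be:

- **(A)** a component of the space of Anosov contact forms;
- **(B)** a component of the space of Anosov metrics;
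- **(C)** the component of $g_H$ in the space of Anosov metrics conformal to $g_H$.

In (B) and (C), identify $M$ with the bundle of rays in $T^*\Sigma$, with projection $\pi$ and antipodal map $\mathcal J$. The metric $e^{2f}g$ then has contact form $e^f\alpha_g$. A function on $M$ is *admissible* if it is smooth and, in (B) and (C), pulled back from $\Sigma$.

## 3. Null tensors

Let $(G_k)$ be the statement that $dC^j=dC^j_*=0$ for all $j\le k$.

**Lemma 1.** Let $0\le k\le n$ and assume $(G_{k-1})$. Then $\dim(C^k\cap\ker d)=\beta_k$, and
$$du\wedge\omega^{n-k}=\alpha\wedge Nu\wedge\omega^{n-k}\qquad(u\in C^k).\tag{3}$$
The same holds for $C^k_*$.

*Proof.* Put $d_0u=du-\alpha\wedge Nu\in C^{k+1}$. Every $v\in C_*^{k-1}$ is closed, so
$$\int\alpha\wedge d_0u\wedge\omega^{n-k}\wedge v=\int u\wedge\omega^{n-k+1}\wedge v=0.$$
The last integrand vanishes because it has top degree and is killed by $\iota_X$. Now (F2) gives (3).

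Suppose $u+\alpha\wedge w$ is closed, with $u\in C^k$ and $w\in C^{k-1}$. Then $du+\omega\wedge w=0$. By (3), $\omega^{n-k+1}\wedge w=0$, so $w=0$. The cocycles of degree $k$ in (F3) are thus $C^k\cap\ker d$. The coboundaries are $\omega\wedge C^{k-2}$. The dimension formula follows by induction. ∎

Consequently $(G_k)$ holds if and only if $\dim C^j\le\beta_j$ for all $j\le k$, and then equality holds. Goodness is equivalent to $(G_n)$. So **goodness is an open condition**, and it implies (1).

Let $Z^k\subset C^k$ consist of the closed forms that are primitive, meaning $u\wedge\omega^{n-k+1}=0$. Define $Z_*^k$ in the same way. For $T=\sum T_{ij}u_i\otimes v_j\in Z^k\otimes Z_*^k$, put
$$\mu_T=\sum T_{ij}\,u_i\wedge v_j\wedge\omega^{n-k}.$$
Call $T$ **null** if $\int f\alpha\wedge\mu_T=0$ for all admissible $f$.

In (B) and (C) we also require a null tensor to have the form $\sum T_{ij}u_i\otimes\mathcal J^*u_j$ with $T_{ij}=T_{ji}$. Since $\mathcal J^*\alpha=-\alpha$ and $\deg\mathcal J=(-1)^{n+1}$, such a tensor satisfies
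$$\int(F\circ\mathcal J)\,\alpha\wedge\mu_T=\int F\,\alpha\wedge\mu_T\qquad(F\in C^\infty(M)).\tag{4}$$

**Proposition 2.** If $\mathcal V$ has no good element, then every element of $\mathcal V$ has a nonzero null tensor of some degree in $\{1,\dots,n\}$.

*Proof.* The dimensions of $C^j$, $C^j\cap\ker N$ and $C^j\cap\ker N^2$ are locally constant on an open dense subset of $\mathcal V$. Having a nonzero null tensor is a closed condition. So it suffices to treat $\alpha$ in this subset.

Let $k\le n$ be minimal such that $(G_k)$ fails. This $k$ is the same at nearby points. For real admissible $f$, put $\alpha_\tau=e^{\tau f}\alpha$ and $\omega_\tau=d\alpha_\tau$. We will find nonzero $U\in Z^j$ and $V\in Z_*^j$, independent of $f$, and a continuous extension $U_\tau$ of $U$, such that
$$\int\alpha_\tau\wedge U_\tau\wedge V\wedge\omega_\tau^{n-j}=0=\int\alpha\wedge U_\tau\wedge V\wedge\omega^{n-j}.\tag{5}$$
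We have $\alpha_\tau\wedge\omega_\tau^{n-j}=e^{(n-j+1)\tau f}\alpha\wedge\omega^{n-j}$. Subtract the two identities, divide by $\tau$, and let $\tau\to0$. This shows that $U\otimes V$ is null. In (B) and (C) we choose the coresonant data below as the $\mathcal J^*$-images of the resonant data, so that $V=\pm\mathcal J^*U$.

*Case 1: some $u\in C^k\cap\ker N$ is not closed.* Then $k<n$ by (3). By (F2) and Lemma 1 there is also a non-closed $v\in C_*^k\cap\ker N$. Extend $u$ to a regular family of resonant forms $u_\tau$ with $N_\tau u_\tau=0$. Take $j=k+1$, $U_\tau=du_\tau$ and $V=dv$. By (3),
$$U_\tau\wedge\omega_\tau^{n-k}=0,\qquad V\wedge\omega^{n-k}=0.$$
So both forms are primitive, and integration by parts gives (5).

*Case 2: all of $C^k\cap\ker N$ is closed.* By dimension count this also holds nearby, and for $C^k_*$. Since $(G_k)$ fails, there are $w\in C^k$ and $w_*\in C_*^k$ in $\ker N^2\setminus\ker N$. Extend $w$ to a regular family $w_\tau\in\ker N_\tau^2$. Take $j=k$, $U_\tau=N_\tau w_\tau$ and $V=Nw_*$.

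These forms are closed. They are primitive because $N$ vanishes on $C^{2n-k+2}\cong C^{k-2}$, and likewise for $C_*$. By (3), the forms $\alpha_\tau\wedge U_\tau\wedge\omega_\tau^{n-k}$ and $\alpha\wedge V\wedge\omega^{n-k}$ are exact, which gives (5). Finally $k\ne0$, since nonzero constants $U,V$ would violate (5). ∎

## 4. One good element suffices

In setting (B), the second assertion below is contained in [HT, Theorem 5]. We give a proof that covers all three settings. Fix a real analytic structure, in (C) the one defined by $g_H$.

**Proposition 3.** Along a jointly real analytic path $\alpha_s$ in $\mathcal V$, each $\zeta_k(\lambda,s)$ is jointly analytic. If $\mathcal V$ has a good element, then good elements are dense in $\mathcal V$.

*Proof.* Fix $s_1$. Cut each closed orbit of $X_{s_1}$ by analytic sections at time gaps bounded above and below, using norms adapted to $E_u\oplus E_s$. The transition maps and times extend holomorphically to complex balls of uniform size.

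The contraction proof of the closing lemma, in the supremum norm on cyclic sequences, continues the orbit holomorphically to $s$ in a disc $\mathbb D$ about $s_1$. The disc is independent of the orbit; compare [KKPW]. Complexified stable and unstable cones persist. After shrinking $\mathbb D$,
$$|\ell_\gamma(s)-\ell_\gamma|\le\ell_\gamma/4,\qquad\|P_\gamma(s)\|\le e^{C\ell_\gamma},\qquad|\det(1-P_\gamma(s))|\ge C^{-1}.$$
For real $s$ these are all the closed orbits, by structural stability, and $|\det(1-P_\gamma)|=(-1)^n\det(1-P_\gamma)$.

Thus (F1) defines a bounded holomorphic function $\sum_jc_j(s)(\lambda-\lambda_0)^j$ for $s\in\mathbb D$ and $\lambda$ near a point $\lambda_0\in i\mathbb R_+$ of large modulus. The functions $j^{-1}\log|c_j|$ are subharmonic and uniformly bounded above. They tend to $-\infty$ at each real $s$, because $\zeta_k(\cdot,s)$ is entire.

Integrating against harmonic measure on the two half-discs shows that they tend to $-\infty$ everywhere. By Hartogs' lemma the convergence is locally uniform. Hence $\zeta_k$ is holomorphic on $\mathbb C\times\mathbb D$.

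By §3, $\alpha_s$ is good exactly when $\prod_{k\le n}\partial_\lambda^{\beta_k}\zeta_k(0,s)\ne0$. So on a compact analytic path with one good point, all but finitely many points are good. Analytic tensors are dense. By polynomial approximation of paths, any two nonempty open subsets of $\mathcal V$ are joined by an analytic path in $\mathcal V$. Since goodness is open, density follows. ∎

It remains to find one element of $\mathcal V$ with no nonzero null tensor.

## 5. Model orbits and rescaling

A closed orbit $\gamma$ is a *model orbit* if it has a local section with coordinates $(x,y)\in\mathbb R^n\times\mathbb R^n$ in which $\omega=\sum dy_i\wedge dx_i$ and the return map is
$$(x,y)\mapsto(\Lambda Ox,\Lambda^{-1}Oy),\qquad\Lambda>1,\quad O\in SO(n).$$
We take $x$ compatible with a fixed orientation of $E_u$.

A form $u\in Z^k$ descends to local orbit spaces and is invariant under the return map. Its pullback to $\{x=0\}$ is defined by the wavefront condition. By invariance this pullback extends to a closed tempered $k$-form $u^s$ on $\mathbb R^n$, invariant under $\Lambda^{-1}O$. Similarly, $v\in Z^k_*$ gives a form $v^u$ on $\{y=0\}$.

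### 5.1 Injectivity of restriction

In the section, the stable leaf through $(q,0)$ is a Lagrangian graph
$$x=G_q(y)=q+S(q)y+O(|y|^2),\qquad S(q)\in\mathrm{Sym}_n.$$
Call $\gamma$ *generic* if no nonzero polynomial of degree at most $2n$ on $\mathbb R^n\times\mathrm{Sym}_n$ vanishes at all the points $(q,S(q))$, and the same holds for the reversed flow.

Finitely many points witness genericity. So it persists under small perturbations that leave the flow near $\gamma$ unchanged.

**Lemma 4.** Let $\gamma$ be generic and $1\le k\le n$. Then $u\mapsto\widehat{u^s}|_{\mathbb R^n\setminus0}$ is injective on $Z^k$. The same holds for $v\mapsto\widehat{v^u}|_{\mathbb R^n\setminus0}$ on $Z^k_*$.

*Proof.* Suppose $u\neq0$ is in the kernel. Then $u^s$ is a polynomial form of positive degree invariant under a contraction, so $u^s=0$. The weak stable manifold of $\gamma$ is dense, and local weak stable leaves vary continuously in $C^\infty$. Hence $u$ pulls back to zero on every weak stable leaf.

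On the other hand, some *coefficient* of $u$ has nonzero restriction to $\{x=0\}$. Otherwise the same density argument would make every coefficient vanish on every stable leaf. The stable foliation is absolutely continuous with leafwise smooth conditional densities (see [We]). The disintegration formula extends by continuity to forms with wavefront set in $E_u^*$, so we would get $u=0$. (For a stronger support theorem, see [LP].)

Expand $u$ in a Taylor series in $x$, with terms $x^\nu u_{\nu IJ}(y)\,dx^I\wedge dy^J$ and distributions $u_{\nu IJ}$. Give such a term the weight $|\nu|+2|I|$. By the previous paragraph, the least weight $w$ of a nonzero term is at most $2n$.

Apply $m$ inverse returns to the leaf $x=G_q(y)$, along a sequence $m\to\infty$ with $O^m\to1$. With $\varepsilon=\Lambda^{-m}$, the new leaf is $x=\varepsilon O^{-m}G_q(\varepsilon O^my)$. On it,
$$x=\varepsilon(q+o(1)),\qquad dx=\varepsilon^2(S(q)+o(1))\,dy$$
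in $C^\infty$. All $x$-derivatives of the coefficients of $u$ have bounded restrictions to graphs converging to $\{x=0\}$. So Taylor's formula with integral remainder applies. Dividing the vanishing pullback by $\varepsilon^w$ and taking the limit gives
$$\sum_{|\nu|+2|I|=w}q^\nu u_{\nu IJ}(y)\,(S(q)dy)^I\wedge dy^J=0.$$

Pair with a test function $\phi(y)$. By genericity, the resulting polynomial identity holds for all $(q,S)$. Thus for each $\nu$ the constant form
$$\sum_{2|I|=w-|\nu|}\langle u_{\nu IJ},\phi\rangle\,dx^I\wedge dy^J$$
vanishes on all Lagrangian graphs, hence on all Lagrangian subspaces. It is primitive, because $\omega$ has constant coefficients and bidegree $(1,1)$.

The primitive $k$-forms are an irreducible representation of the symplectic group. Those vanishing on all Lagrangians form a proper invariant subspace, so they are zero. This contradicts the choice of $w$. The statement for $v$ follows by reversing time. ∎

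### 5.2 Rescaling at a connecting orbit

Let $c$ be an orbit from a model orbit $\gamma_-$ to a model orbit $\gamma_+$, possibly the same one. Write $(x,y)$ and $(x',y')$ for the coordinates at the two ends, and fix points $(q,0)$ and $(0,q')$ of $c$. Let $P_c$ be the differential of the transition map between these points, and let
$$B=B_c=\partial x'/\partial x$$
be its upper left block. Transversality and orientability give $B\in GL^+(n)$.

Therefore $(a,b)=(y,x')$ are coordinates on the orbit space near $c$. These are Shilnikov's cross coordinates. Since $P_c$ is symplectic, $\partial y'/\partial a=B^{-\mathsf T}$ at the origin.

Put $\Psi_{r,s}(a,b)=(ra,sb)$, with $(a,b)$ in a fixed ball and $r,s$ small. Apply $m$ inverse returns at $\gamma_-$ and $m'$ returns at $\gamma_+$, where $\Lambda_-^mr$ and $\Lambda_+^{m'}s$ are comparable to a small fixed constant. By invariance, $\Psi_{r,s}^*u=(F^-)^*u$ and $\Psi_{r,s}^*v=(F^+)^*v$, where $F^\pm$ map into the two sections and
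$$F^-(a,b)=(O(r),\,C_-a),\qquad F^+(a,b)=(C_+b,\,O(s)).\tag{6}$$
The errors are in $C^\infty$. The matrices $C_-=r\Lambda_-^mO_-^{-m}$ and $C_+=s\Lambda_+^{m'}O_+^{m'}$ stay in a compact subset of $GL(n)$.

The leaf $\{b=0\}$ is Lagrangian, so $\omega=\sum da_i\wedge d\big(x_i(a,b)-x_i(a,0)\big)$. Hence, in $C^\infty$,
$$(rs)^{-1}\Psi_{r,s}^*\omega=\sum da_i\wedge(B^{-1}db)_i+O(r+s).\tag{7}$$

For $T=\sum T_{ij}u_i\otimes v_j$, define
$$T^\flat(a,b)=\sum T_{ij}\,u_i^s(a)\otimes v_j^u(b),$$
with $u_i^s$ taken at $\gamma_-$ and $v_j^u$ at $\gamma_+$. This is a tempered distribution with values in $\wedge^k\mathbb C^n\otimes\wedge^k\mathbb C^n$. Put $\operatorname{tr}_B(e\otimes e')=\langle(\wedge^kB)e,e'\rangle$, using the standard bilinear pairing.

By recurrence in a compact abelian group, there is a sequence $h\to0$, with integers $m,m'$, along which $h\Lambda_-^mO_-^{-m}\to1$ and $h\Lambda_+^{m'}O_+^{m'}\to1$. Along this sequence, (6), (7) and continuity of pullbacks and products give
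$$h^{-2(n-k)}\Psi_{h,h}^*\mu_T\ \longrightarrow\ \pm\frac{(n-k)!}{\det B}\,\operatorname{tr}_BT^\flat\;da\,db\qquad\text{in }\mathcal D'(\mathbb R^{2n}).\tag{8}$$

## 6. Proof of Theorem A

We use the logarithmic cutoff from Gromov's local flexibility lemma (see [BH]). There are functions $0\le\chi_\varepsilon(\rho)\le1$, equal to $1$ near $0$ and supported in $\rho\le\varepsilon$, with $\rho|\chi_\varepsilon'|+\rho^2|\chi_\varepsilon''|\le\varepsilon$. If $\rho$ is the distance to an embedded curve and $A=O(\rho^2)$ is a smooth tensor, then
$$\chi_\varepsilon A\to0\text{ in }C^1,\qquad\partial^2(\chi_\varepsilon A)=\chi_\varepsilon\partial^2A+o(1).\tag{9}$$

**Step 1: creating a model orbit.** Take $\alpha\in\mathcal V$ and a primitive closed orbit $\gamma$. Give $E_u$ the norm $|\cdot|_u^2=\int_0^{t_1}|d\varphi_t\cdot|^2dt$ with $t_1$ large, and give $E_s$ the $\omega$-dual norm. Then $q=|\cdot|_u^2-|\cdot|_s^2$ satisfies $\mathcal L_Xq>0$ on $\ker\alpha$. Extend $q$ to $TM$ with kernel $\mathbb RX$.

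Choose a smooth $\tilde q$ such that $\tilde q$ and $\mathcal L_X\tilde q$ are uniformly close to $q$ and $\mathcal L_Xq$. It is obtained by approximating $q$ uniformly and then averaging over a short flow time.

Choose tubular coordinates $(t,x,y)$ such that, along $\gamma$, $\partial_t=X$, the $\partial_{x_i}$ are an orthonormal frame of $E_u$, and the $\partial_{y_i}$ are the dual frame of $E_s$. The form $\alpha-dt-y\cdot dx$ and its exterior derivative vanish along $\gamma$. After adding to $t$ a function quadratic in $(x,y)$, this form is $O(\rho^2)$.

The form $\alpha'=(1-x\cdot y)dt+y\cdot dx$ has Reeb field $X'=\partial_t+x\cdot\partial_x-y\cdot\partial_y$. Along $\gamma$ we have $\mathcal L_{X'}q>0$ on $\ker\alpha$. Also $X'=X$ there, so $\mathcal L_{X'}-\mathcal L_X$ acts algebraically along $\gamma$. Hence $\mathcal L_{X'}\tilde q>0$ on $\ker\alpha$ near $\gamma$.

Put $\alpha_s=\alpha+s\chi_\varepsilon(\alpha'-\alpha)$ for $0\le s\le1$. The first derivatives of a Reeb field are affine in the second derivatives of the form. So (9) gives
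$$\mathcal L_{X_s}\tilde q=(1-s\chi_\varepsilon)\mathcal L_X\tilde q+s\chi_\varepsilon\mathcal L_{X'}\tilde q+o(1).$$
For small $\varepsilon$ this is positive on $\ker\alpha_s$. By (F5) the path stays in $\mathcal V$. At $s=1$, $\gamma$ is a model orbit.

**Step 2: homoclinic data.** Take a small flow box on a homoclinic orbit $c$ of $\gamma$, away from $\gamma$, with $\alpha=dt+y\cdot dx$. Add a cutoff of $Q(x,y)\,dt$ to $\alpha$, where $Q$ is a small quadratic form. This keeps $c$ and moves $P_c$ to any nearby symplectic matrix. The box can be chosen to avoid any finite set of other homoclinic orbits.

Treat homoclinic orbits one at a time. Suppose a nonzero polynomial $p$ of degree at most $2n$ vanishes at the pairs $(q,S(q))$ chosen so far. Homoclinic points are dense in $\{y=0\}$, so we can pick a new one with $p(q,\cdot)\not\equiv0$. Then perturb so that $p(q,S(q))\ne0$. The dimension of the space of such polynomials drops. After finitely many steps, in both time directions, $\gamma$ is generic.

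Each further $B_c$ can be moved through an open subset of $GL(n)$, and $\wedge^k\mathbb C^n$ is irreducible. By Burnside's theorem, finitely many more steps give orbits $c_j$ such that the matrices $\wedge^kB_{c_j}$ span $\operatorname{End}(\wedge^k\mathbb C^n)$ for each $k$.

**Step 3: conclusion.** Let $T$ be null for the resulting form, so that $\mu_T=0$. By (8), $\operatorname{tr}_{B_{c_j}}T^\flat=0$ for all $j$. Hence $T^\flat=0$, and Lemma 4 gives $T=0$. Propositions 2 and 3 now prove Theorem A. ∎

## 7. Preparing a metric

From now on we are in setting (B) or (C). For an Anosov metric, $E_u$ and $E_s$ are transverse to the vertical bundle [K]. They are graphs of symmetric solutions $U_u>U_s$ of the Riccati equation $\dot U+U^2+R=0$, where $R$ is the curvature operator along the geodesic.

**Lemma 5.** Let $g$ be Anosov. Suppose $g_\varepsilon\to g$ in $C^1$, and $\sec_{g_\varepsilon}\le\sec_g+o(1)$ uniformly on 2-planes. Then $g_\varepsilon$ is Anosov for small $\varepsilon$.

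*Proof.* The field $U=(U_u+U_s)/2$ satisfies $\dot U+U^2+R=-\frac14(U_u-U_s)^2<0$. Smooth it as in §6, keeping the strict inequality. Transfer it to $g_\varepsilon$ by the positive isometry between the two metrics. Then $\dot U+U^2$ changes by $o(1)$, so the inequality persists.

On normal Jacobi fields $Y$, the nondegenerate form $\langle Y,\dot Y-UY\rangle$ has derivative
$$|\dot Y-UY|^2-\langle(\dot U+U^2+R)Y,Y\rangle.$$
This is positive definite, so (F5) applies. ∎

A closed geodesic of length $\ell$ near which the curvature is $-\kappa^2$ is a model orbit. To see this, use the metric $dt^2+e^{2\kappa t}|dw|^2$ with deck transformation $(t,w)\mapsto(t-\ell,e^{\kappa\ell}Ow)$. Label nearby geodesics by $x=w(+\infty)$ and the conserved momentum $y=e^{2\kappa t}\dot w$. Then
$$w(t)=x-\int_t^\infty\frac{e^{-2\kappa s}\,y}{\sqrt{1-e^{-2\kappa s}|y|^2}}\,ds.\tag{10}$$
The integral is a gradient in $y$, so $\omega=\sum dy_i\wedge dx_i$. The return map has the required form with $\Lambda=e^{\kappa\ell}$.

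**Proposition 6.** There are a metric $g\in\mathcal V$, geometrically distinct closed geodesics $\gamma_-,\gamma_0,\gamma_+$, a closed neighbourhood $\mathcal T\subset\Sigma$ of their union, and a compact $\mathcal J$-invariant set $\mathcal F\subset M$ with the following properties.

1. The curvature is constant on $\mathcal T$, and the only complete geodesics in $\mathcal T$ are these three. The model orbits $\gamma_\pm$ are generic.
2. $\mathcal F$ is a countable union of orbits and contains $\gamma_-,\gamma_0,\gamma_+$. No orbit of $\mathcal F$ except $\gamma_-$ is forward asymptotic to $\gamma_-$. No orbit of $\mathcal F$ except $\gamma_+$ is backward asymptotic to $\gamma_+$.
3. $\mathcal F$ contains orbits $c_i$ from $\gamma_-$ to $\gamma_+$ such that $\bigcup_i\mathbb R_+B_{c_i}$ is dense in $GL^+(n)$.

*Proof.* **Step 1: constant curvature near three geodesics.** In (C), take $g_H$ and any three geometrically distinct primitive closed geodesics.

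In (B), a small perturbation gives three disjoint simple closed geodesics, since in dimension at least 3 all closed geodesics of a generic metric are simple and disjoint [R]. In Fermi coordinates about each, let $g_\kappa$ be the metric of curvature $-\kappa^2\le\min\sec_g$ in Fermi form. It is rotationally invariant, hence well defined on the tube, and $g_\kappa-g=O(\rho^2)$. By (9) and Lemma 5, the path $g+s\chi_\varepsilon(g_\kappa-g)$, $0\le s\le1$, stays Anosov. Pass to its endpoint.

In both settings, a sufficiently thin $\mathcal T$ contains no other complete geodesic. Indeed, a limit of complete geodesics in shrinking neighbourhoods is one of the three, and a hyperbolic closed orbit is an isolated invariant set.

Take the sections so small that the return segments, the forward rays of the points $(0,y)$, and the backward rays of the points $(x,0)$ all lie over the interior of $\mathcal T$. All later changes are conformal and supported outside $\mathcal T$.

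**Step 2: prescribing $B_c$.** Choose an orbit $c^-$ from $\gamma_-$ to $\gamma_0$ and an orbit $c^+$ from $\gamma_0$ to $\gamma_+$. Choose distinct homoclinic orbits $c^j$ of $\gamma_0$, one for each elementary matrix with off-diagonal entry in $\{\pm1,\pm\sqrt2\}$. These matrices generate a dense subsemigroup of $SL(n,\mathbb R)$. We will make each $B_{c^j}$ a positive multiple of its assigned matrix $B$.

Take a short arc $[-\delta,\delta]$ of $c=c^j$ outside $\mathcal T$. Choose it to meet neither the rest of $c$ nor the other chosen geodesics. Let $Q(t)$ be a symmetric matrix compactly supported in the open arc, and in Fermi coordinates put
$$f=\tfrac12\chi_\varepsilon(|w|)\langle Q(t)w,w\rangle.\tag{11}$$
For the metric $e^{2f}g$, the arc is still a geodesic, with curvature operator $R-Q$. If $Q\ge0$, then $\operatorname{Hess}f\ge-o(1)$ by (9). In that case Lemma 5 shows that $e^{2sf}g$ is Anosov for $0\le s\le1$ and small $\varepsilon$.

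Let $Y_u$ and $Y_s$ be the Jacobi tensors along $c$ defined by $\partial_x$ at the start and $\partial_{y'}$ at the end. Evaluating $\omega$ on them gives
$$B_c=Y_s^{\mathsf T}(U_s-U_u)Y_u.$$
Put $B_2=Y_s(0)$ and $B_1=-B_2^{-\mathsf T}B$. Then $B_1$ lies in the same component of $GL(n)$ as $Y_u(0)$.

Products of positive definite matrices exhaust $GL^+(n)$. So there is a smooth symmetric $U_0(t)$ on $[-\delta,0]$, equal to $U_u$ for $t\le-\delta/2$ and to $0$ near $t=0$, such that $\dot Y=U_0Y$ carries $Y_u(-\delta)$ to $B_1$.

Let $\theta$ be smooth and nondecreasing, equal to $0$ for $t\le-3\delta/4$, to $e^{-1/(t+3\delta/4)}$ just afterwards, and to $1$ for $t\ge-\delta/2$. Put $U=U_0+A\theta$ and
$$Q=\dot U+U^2+R=A\dot\theta+A^2\theta^2+2A\theta U_0+(\dot U_0+U_0^2+R).$$
The last bracket vanishes for $t\le-\delta/2$, and $\dot\theta/\theta\to\infty$ as $\theta\to0$. Hence $Q\ge0$ for a large constant $A$.

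Carry out the time-reversed construction on $[0,\delta]$, with $U_s$, $Y_s$, $B_2$ and the same $A$. On both sides $R-Q=-A^2$ near $t=0$, so $Q$ is smooth.

For the new metric, $U_u(0)=A$ and $U_s(0)=-A$. The tensors $Y_u(0)$ and $Y_s(0)$ are positive multiples of $B_1$ and $B_2$. So $B_c\in\mathbb R_+B$.

**Step 3: genericity.** On a short arc of a homoclinic orbit of $\gamma_\pm$, let $U$ equal $U_s$ near the right end and any nearby symmetric Riccati solution near the left end. Use (11) with $Q=\dot U+U^2+R$ and a fixed cutoff. This small perturbation moves $S(q)$ to any nearby value.

The procedure of §6, Step 2, now makes $\gamma_\pm$ generic. We choose the arcs away from all previously chosen geodesics.

**Step 4: the set $\mathcal F$.** Fix a word $j_1,\dots,j_m$. For large $L$, shadowing gives an orbit $c$ from $\gamma_-$ to $\gamma_+$ that follows $c^-,c^{j_1},\dots,c^{j_m},c^+$, with $L$ returns near $\gamma_0$ between consecutive pieces. Its transition matrix is
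$$P_c=P^+D^LP^{j_m}\cdots D^LP^{j_1}D^LP^-,\qquad D=\operatorname{diag}(\Lambda_0O_0,\Lambda_0^{-1}O_0).$$
As $L\to\infty$, each factor $P^\bullet$ tends to the transition matrix of the corresponding piece.

Along a sequence with $O_0^L\to1$, we have $\Lambda_0^{-L}D^L\to\operatorname{diag}(1,0)$. Therefore
$$\Lambda_0^{-(m+1)L}B_c\to B_{c^+}B_{c^{j_m}}\cdots B_{c^{j_1}}B_{c^-}.$$

Let $\mathcal G$ be the compact union of the three closed orbits, $c^\pm$ and the $c^j$. We can thus choose orbits $c_i$ satisfying property 3, with $c_i$ in the $1/i$-neighbourhood of $\mathcal G$. Let $\mathcal F$ be the union of $\mathcal G$, the $c_i$, and their images under $\mathcal J$. This set is compact. Property 2 holds because the six oriented closed orbits involved are distinct. ∎

Put $\Omega=\Sigma\setminus(\mathcal T\cup\pi\mathcal F)$. Let $\mathcal B$ be the closure of $C_c^\infty(\Omega;\mathbb R)$ in $C^\infty(\Sigma)$.

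For small $f\in\mathcal B$, the metric $e^{2f}g$ still satisfies Proposition 6. The transition maps along $\mathcal F$ keep the same Taylor series. Distinct geodesics meet at only countably many times, so for all these metrics
$$\text{every orbit outside }\mathcal F\text{ passes over }\Omega.\tag{12}$$

## 8. Averaging over metrics

### 8.1 Singularities in the parameter

For a covector $\xi$ with $\xi(X)=0$, define $\xi^\sharp\in\ker\alpha$ by $\xi=\iota_{\xi^\sharp}\omega$. Let $Y_\xi(t)=d\pi\,d\varphi_t\,\xi^\sharp$ be the associated normal Jacobi field. For $\xi\in E_u^*$ and $\xi'\in E_s^*$, define functionals on $C^1(\Sigma)$ by
$$\sigma^u_\xi(f)=\int_{-\infty}^0df(Y_\xi(t))\,dt,\qquad\sigma^s_{\xi'}(f)=-\int_0^\infty df(Y_{\xi'}(t))\,dt.$$
Both integrals converge exponentially.

**Lemma 7.** Let $u_\tau\in Z^k$ be a regular family for the metrics $e^{2f_\tau}g$, with $\tau$ in an open subset of $\mathbb R^m$. As a distribution in $(z,\tau)$, it has wavefront set in
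$$\tilde E_u^*=\{(\xi,\sigma):\ \xi\in E_u^*,\ \sigma_i=\sigma_\xi^u(\partial_{\tau_i}f_\tau)\}.$$
The same holds for $Z_*^k$, with $E_s^*$ and $\sigma^s$. The estimates are locally uniform in any further parameters.

*Proof.* Consider the flow $\tilde\varphi_t(z,\tau)=(\varphi^\tau_tz,\tau)$. Under its cotangent lift, $\dot\sigma_i=-\xi(\partial_{\tau_i}X)$. When $\xi(X)=0$, differentiating $\iota_X\omega=0$ shows that this equals $d(\partial_{\tau_i}f_\tau)(\xi^\sharp)$.

Let $(\xi,\sigma)$ range over a compact set disjoint from $\tilde E_u^*$. Write $(\xi_t,\sigma_t)$ for its transport backward by time $t$. Split $\xi=\xi^u+\xi^c$, with $\xi^u\in E_u^*$ and $\xi^c\in E_s^*\oplus\mathbb R\alpha$. Then $|\xi_t^u|\le Ce^{-ct}$. Fix a large constant $A$. For large $t$, one of the following holds:

- (i) $|\xi_t|>Ae^{-ct}$, and $\xi_t$ lies outside a fixed conic neighbourhood of $E_u^*$;
- (ii) $|\xi_t|\le Ae^{-ct}$, and $|\sigma_t|\ge c_1>0$.

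Only the bound on $\sigma_t$ needs proof. If $|\xi_t|\le Ae^{-ct}$, then $\xi^c_{t'}=O(e^{-ct})$ for all $0\le t'\le t$. Hence
$$\sigma_t=\sigma-\sigma^u_{\xi^u}(\partial_\tau f_\tau)+O(te^{-ct}).$$
This is bounded away from zero, because $\xi^c\to0$ while $(\xi,\sigma)$ stays away from $\tilde E_u^*$.

Now let $w=w_0e^{-i\phi/h}$ be a test form with $d\phi\notin\tilde E_u^*$ on its support. We must show that $\langle u,w\rangle=O(h^\infty)$. By invariance we may replace $w$ by $\tilde\varphi_t^*w$, where $t=\epsilon\log(1/h)$. The $j$-th derivatives of $\tilde\varphi_t$ are $O(e^{Cjt})$, with $C$ independent of $j$.

Partition $\tilde\varphi_t^*w$ into polynomially many pieces supported in balls of radius $h^{1/2}$. For small $\epsilon$, each piece is a plane wave of frequency $\pm(\xi_t,\sigma_t)/h$ times an amplitude whose $j$-th derivatives are $O(h^{-C-2j/3})$. Its Fourier transform is therefore negligible outside a ball of radius $h^{-3/4}$ about that frequency. Take $c\epsilon<1/4$.

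In case (i), the localized Fourier transform of $u$ is $O(h^\infty)$ on this ball, by the wavefront bound at fixed $\tau$. In case (ii), (2) gives
$$|\hat u(\xi,\sigma)|\le C_j\langle\xi\rangle^{s_0+j}|\sigma|^{-j}=O(h^{-s_0+c\epsilon j})$$
on the ball, for every $j$. All these bounds are uniform in further parameters. ∎

**Lemma 8.** Let $\xi\in E_u^*(z)$ and $\xi'\in E_s^*(z')$, where $z'$ is not on the orbit of $\mathcal Jz$. Assume at least one of the following:

- $\xi\ne0$, and the backward ray of $z$ passes over $\Omega$;
- $\xi'\ne0$, and the forward ray of $z'$ passes over $\Omega$.

Then $\sigma^u_\xi+\sigma^s_{\xi'}$ does not vanish identically on $C_c^\infty(\Omega)$.

*Proof.* By symmetry, assume the first condition. Choose a short embedded arc $I\subset\Omega$ of the backward ray, avoiding $\pi z$ and $\pi z'$. In Fermi coordinates along $I$, test against $f_\varepsilon=\varepsilon\chi(t)\phi(w/\varepsilon)$, with $\chi$ and $\phi$ compactly supported. The differentials $df_\varepsilon$ are bounded. They converge pointwise to $\chi\,d\phi(0)$ on $I$ and to zero elsewhere.

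The two rays cross $I$ non-tangentially at only countably many times. Every other passage traverses $I$ completely. All such passages have the same direction, since neither $z$ nor $z'$ is on the orbit of $\mathcal Jz$. Dominated convergence gives
$$(\sigma^u_\xi+\sigma^s_{\xi'})(f_\varepsilon)\to\int_I\chi(t)\,d\phi(0)\big(Y^u(t)-Y^s(t)\big)\,dt.$$
Here $Y^u$ and $Y^s$ are the sums of $Y_\xi$ and $Y_{\xi'}$ over these passages. They are an unstable and a stable Jacobi field along $I$.

The field $Y^u$ is nonzero. If the orbit of $z$ is not closed, the sum has one term. If it is closed, the sum is a geometric series $(1-P)^{-1}Y$ with $Y\ne0$, where $P$ is the backward return map on $E_u$. Thus $Y^u-Y^s$ is a nonzero Jacobi field, and the limit is nonzero for suitable $\chi$ and $\phi$. ∎

### 8.2 The averaged tensor

Assume, for a contradiction, that $\mathcal V$ has no good element. By Proposition 2 and semicontinuity, there are $k\in\{1,\dots,n\}$ and an open set of small $f\in\mathcal B$ carrying a regular family of nonzero null tensors of degree $k$. We may assume that $\dim Z^k$ is constant there.

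Fix $f_0$ in this open set. Choose $f_1,f_2,\dots\in C_c^\infty(\Omega)$ with dense span in $\mathcal B$. Scale them so that
$$f_\tau=f_0+\sum_{i\ge1}\tau_if_i,\qquad\tau\in[-1,1]^{\mathbb N},$$
converges uniformly in every $C^l$ and stays in the open set. Let $T_\tau$ be the corresponding null tensors. Let $\mathbb E$ denote expectation when the $\tau_i$ are independent, with a common density in $C_c^\infty(-1,1)$. Define
$$K(\eta,\eta')=\widehat{\mathbb E\,T_\tau^\flat}(\eta,\eta').$$

By Lemma 4, $\widehat{T_0^\flat}$ is not identically zero on $(\mathbb R^n\setminus0)^2$. Scaling the $f_i$, $i\ge1$, down further, we arrange that
$$K\not\equiv0\quad\text{on }(\mathbb R^n\setminus0)^2.\tag{13}$$

Regard $T_\tau$ as a distribution on $M\times M$. Let $F$ be a smooth map into $M\times M$ and $\phi$ a real phase, both defined near a compact set $D$. Call $(F,\phi)$ *nonstationary* if the following hold on $D$ for all $\tau$:

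- $d\phi\ne0$, and $F^*$ is injective on $E_u^*\oplus E_s^*$;
- every solution $(\xi,\xi')\in E_u^*\oplus E_s^*$ of $F^*(\xi,\xi')=d\phi$ satisfies the hypotheses of Lemma 8.

**Lemma 9.** If $(F,\phi)$ is nonstationary, then
$$\mathbb E\big\langle F_\tau^*T_\tau,\ A_\tau e^{-i\phi_\tau/h}\big\rangle=O(h^\infty).$$
This holds uniformly over families $F_\tau,\phi_\tau,A_\tau$ bounded with all derivatives, with $\operatorname{supp}A_\tau\subset D$, provided $(F_\tau,\phi_\tau)$ is sufficiently close to $(F,\phi)$. Closeness is measured in $C^1$ in the variables of $D$ and a fixed finite number of the $\tau_i$.

*Proof.* By Lemma 8 and compactness, there is $m$ such that
$$\sigma=\big((\sigma^u_\xi+\sigma^s_{\xi'})(f_i)\big)_{i\le m}\neq0$$
for every $\tau$ and every solution of $F^*(\xi,\xi')=d\phi$.

Freeze the $\tau_i$ with $i>m$. By Lemma 7 and the product rule, the wavefront set of $T_\tau(z,z')$ in $(z,z',\tau_1,\dots,\tau_m)$ consists of covectors $(\xi,\xi',\sigma)$ with $\sigma$ given by this formula. So the pullback by $F$ is defined, and its wavefront set avoids $\pm(d\phi,0)$.

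This separation persists under $C^1$-small changes of the map and the phase. Nonstationary phase gives $O(h^\infty)$ after integration in $\tau_1,\dots,\tau_m$. The bound is uniform in the frozen variables, which range over a compact set. ∎

## 9. Proofs of Theorems B and C

We contradict (13). Fix one of the orbits $c=c_i$ of Proposition 6. Put $B=B_c$, and fix $\xi_0\in\mathbb R^n\setminus0$.

**Step 1: isolating one geodesic.** Use the coordinates $(t,w)$ of (10) along the final part of $c$, and write $w_c(t)$ for its projection. Choose a point $z_0$ of $c$ with large coordinate $t=t_0$, such that the fibre through $z_0$ meets $\mathcal F$ only in $z_0$ and $\mathcal Jz_0$. This excludes only countably many $t_0$.

Put $\psi=\xi_0\cdot(w-w_c(t))$, a function on $\Sigma$ near $\pi z_0$. In the coordinates $(t,a,b)$ near $z_0$,
$$\psi=\eta(t)\cdot a+\eta'(t)\cdot b+O(|a|^2+|b|^2).$$
The coordinates depend on $\tau$, but $\eta$ and $\eta'$ do not. Put $\varrho=e^{-2\kappa t}/(2\kappa)$. From (10) and $\partial y'/\partial a=B^{-\mathsf T}$ we get
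$$\eta(t)=-\varrho\big(B^{-1}\xi_0+O(\varrho)\big),\qquad\eta'(t)=\xi_0+O(\varrho).\tag{14}$$
In particular both vectors are nonzero.

Let $\rho\in C^\infty(M)$ equal $1$ near $z_0$ and have small support. Then take $\chi\in C^\infty(\Sigma)$ supported so close to $\pi z_0$ that the support of $(1-\rho-\rho\circ\mathcal J)\chi$ misses $\mathcal F$.

On that support, the diagonal map and the phase $\psi$ form a nonstationary pair. Indeed, if $\xi+\xi'=\pi^*d\psi$, then $\xi^\sharp+\xi'^\sharp$ is a nonzero vertical vector. So both $\xi$ and $\xi'$ are nonzero, and (12) applies.

Since $T_\tau$ is null, Lemma 9 and (4) give
$$I(h):=\mathbb E\int\rho\chi\,e^{-i\psi/h}\,\alpha_\tau\wedge\mu_{T_\tau}=O(h^\infty).\tag{15}$$

**Step 2: the leading term.** Let $1=\sum_{i\ge0}\vartheta_i$ be a dyadic partition of unity on $\mathbb R^n$, with $\vartheta_i$ supported where $|a|\asymp2^i$ for $i\ge1$. Let $I_{ij}(h)$ be the integral (15) with the factor $\vartheta_i(a/h)\vartheta_j(b/h)$ inserted. We claim that for every $L$,
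$$|I_{ij}(h)|\le C_L\,h^{2(n-k)}\,2^{-L\max(i,j)}.\tag{16}$$

Put $r=2^ih$ and $s=2^jh$. Both are small whenever the piece is nonzero, because $\rho$ has small support. Fix $t$ and change variables by $\Psi_{r,s}$. By (7), we obtain $(rs)^{n-k}$ times a pairing of $(F^-,F^+)^*T_\tau$ with a $C^\infty$-bounded amplitude and the exponential. For $i=j=0$ the exponential is also bounded in $C^\infty$, which proves (16).

Suppose $i\ge j$ and $i\ge1$. The large parameter is $r/h=2^i$ and the phase is $\psi(t,ra,sb)/r$. By (6), the map and the phase are within $O(r)$ of
$$F(a,b)=\big((0,C_-a),(C_+b,0)\big),\qquad\phi=\eta(t)\cdot a+\tfrac sr\,\eta'(t)\cdot b.$$
This estimate includes all derivatives, also those in $\tau$. The pairs $(F,\phi)$ lie in a compact family, with $s/r\in[0,1]$. Each member is nonstationary on the support of the amplitude, for the following reasons.

- $F^*$ is an isomorphism on $E_u^*\oplus E_s^*$, and $\eta(t)\ne0$ forces $\xi\ne0$.
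- The point $z=(0,C_-a)$ is forward asymptotic to $\gamma_-$, and $a\ne0$. So $z\notin\mathcal F$ by Proposition 6(2). Its forward ray stays over $\mathcal T$, so by (12) its backward ray passes over $\Omega$.
- The point $z'=(C_+b,0)$ is backward asymptotic to $\gamma_+$, whereas $\mathcal Jz$ is backward asymptotic to $\mathcal J\gamma_-$.

If the support of $\rho$ was chosen small enough, Lemma 9 gives (16). The case $j>i$ is symmetric.

The same argument applies directly to the limit maps and linear phases. It shows that the Fourier transforms of $\vartheta_i(a)\vartheta_j(b)\,\mathbb ET_\tau^\flat$ are locally uniformly summable on $(\mathbb R^n\setminus0)^2$. Their sum is $K$. Hence **$K$ is continuous there**.

Divide (15) by $h^{2(n-k)}$ and let $h\to0$ along the sequence in (8). By (8), (16) and dominated convergence,
$$\int\chi(t,w_c(t))\,j(t)\,\operatorname{tr}_BK(\eta(t),\eta'(t))\,dt=0,$$
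where $j(t)=\alpha(\partial_t)>0$ along $c$. Since $\chi$ is arbitrary near $\pi z_0$,
$$\operatorname{tr}_BK(\eta(t_0),\eta'(t_0))=0.\tag{17}$$

**Step 3: $K$ vanishes.** Invariance of the forms $u^s$ gives
$$K(\eta,\eta')=\Lambda_-^{m(n-k)}\,(\wedge^kO_-^{-m}\otimes1)\,K(\Lambda_-^mO_-^m\eta,\eta').$$
Given $r>0$, let $m\to\infty$ with $O_-^m\to1$, and choose allowed times $t_0$ with $\Lambda_-^m\varrho(t_0)\to r$. Then (14) and (17) give
$$\operatorname{tr}_BK(-rB^{-1}\xi_0,\xi_0)=0.$$

The function $K$ does not depend on the orbit $c_i$. By Proposition 6(3) and continuity,
$$\operatorname{tr}_BK(\eta,-B\eta)=0\qquad\text{for all }B\in GL^+(n),\ \eta\ne0.$$

Fix $\eta,\eta'\ne0$. The forms $u^s$ and $v^u$ are closed, so
$$K(\eta,\eta')\in E_\eta\otimes E_{\eta'},\qquad E_\eta:=\eta\wedge\big({\textstyle\bigwedge^{k-1}}\mathbb C^n\big).$$
Since $n\ge2$, the matrices $B\in GL^+(n)$ with $B\eta=-\eta'$ form a coset of the stabilizer of $\eta$. That stabilizer acts irreducibly on $E_\eta\cong\bigwedge^{k-1}(\mathbb C^n/\mathbb C\eta)$. By Burnside's theorem, the maps $\wedge^kB$ span $\operatorname{Hom}(E_\eta,E_{\eta'})$.

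The standard pairing is nondegenerate on $E_{\eta'}$, because $\eta'$ is real. Hence $K(\eta,\eta')=0$, contradicting (13).

So $\mathcal V$ has a good element. By §3 and Proposition 3, good elements are open and dense in $\mathcal V$, in both settings (B) and (C).

**Proof of Theorem B.** It remains to evaluate (1). The Gysin sequence gives $b_k(M)=b_k(\Sigma)$ for $k<n$, and $b_n(M)=b_n(\Sigma)+\delta$. Substitute these into (1), put $j=n+1-k$, and apply Poincaré duality on $\Sigma$. ∎

**Proof of Theorem C.** Let $\mathcal W$ be a small convex neighbourhood of $0$ in $C^\infty(\Sigma;\mathbb R)$. For $f\in\mathcal W$, let $p_k(\lambda,f)$ be the monic polynomial whose roots, with multiplicity, are the zeros of $\zeta_k$ for $e^{-2f}g_H$ in the disc of (F4).

The product $p_kp_{k-1}$ is the characteristic polynomial of $-iN$ on the range of $\Pi_\alpha$. So the coefficients of $p_k$, and all their directional derivatives, are continuous in $f$. By §3, the metric $e^{-2f}g_H$ is good exactly when
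$$\Delta(f):=\prod_{k\le n}\partial_\lambda^{\beta_k}p_k(0,f)\ne0.$$

Let $\mathcal O$ be the set of $f$ for which $\tau\mapsto\Delta(\tau f)$ has a nonzero Taylor series at $0$. This set is open, and each $f\in\mathcal O$ has the required property.

To prove density, let $\mathcal U$ be a nonempty open set of functions. Choose $\tau_0>0$ such that $\tau_0\mathcal U$ meets $\mathcal W$. Good metrics are open and dense in setting (C). So there is a real analytic $f\in\mathcal U$ with $\tau_0f\in\mathcal W$ and $\Delta(\tau_0f)\ne0$. By Proposition 3 and the argument principle, $\Delta(\tau f)$ is analytic near $[0,\tau_0]$. It is not identically zero, so $f\in\mathcal O$. ∎
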